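\documentclass[11pt]{amsart}
\usepackage[parfill]{parskip}
\usepackage{fullpage}
\usepackage{amssymb,amsmath}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SP}{\mathrm{Sp}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\newcommand{\SF}[1]{{\mathbb S}_{#1}}
\newcommand{\Vor}{\mathcal V}
\newcommand{\T}{\mathcal T}
\newcommand{\W}{\mathcal W}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fsl}{\mathfrak{sl}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{question}[proposition]{Question}
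\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\title{Cusp forms on $\GL_4$ and the even-dimensional homology\\ of automorphism groups of free groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the even-dimensional rational Betti numbers of $\Out(F_n)$ are unbounded. For even $n$ the group $H_{2n-4}(\Out(F_n);\Q)$, which lies one degree below the virtual cohomological dimension and contains a Morita class, has dimension at least $n^3/17280-O(n^2)$. The classes are assembled, in the sense of Conant, Hatcher, Kassabov and Vogtmann, from a graph of rank four, and they remain independent in the homology of $\GL_n(\Z)$. They come from cusp forms on $\GL_4$, among them the lifts of Siegel modular forms of genus two. The main step is a comparison of $\Out(F_4)$ with $\GL_4(\Z)$ through the tropical Torelli map.
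\end{abstract}

\maketitle

\section*{Introduction}

Homology is taken with rational coefficients unless other coefficients are displayed. The groups $H_i(\Out(F_n))$ vanish for $i>2n-3$ \cite{CV}, and also for fixed $i>0$ once $n$ is large \cite{Gal}. In between there is a great deal of homology in odd degrees, because the Euler characteristic is eventually negative and grows superexponentially \cite{BoV}.

Much less is known in even degrees. Morita \cite{Mor} defined one class in $H_{2n-4}(\Out(F_n))$ for each even $n\ge4$, and Kupers, Miller and Patzt \cite{KMP} have recently shown that these classes are nonzero. Computer calculations give a further class in $H_8(\Out(F_7))$ \cite{Bar} and show that $H_{12}(\Out(F_8))$ has dimension three \cite{GVW}. As far as we know, it has remained open whether the even-dimensional Betti numbers are bounded.

There have been two opposing predictions. A conjecture of Church, Farb and Putman \cite{CFP} implies that the homology in any fixed codimension stays bounded as $n$ grows. Conant, Hatcher, Kassabov and Vogtmann \cite{CHKV}, following \cite{CKV}, expected growth in codimension one. They studied the groups $\Gamma_{k,s}$ of homotopy classes of self-equivalences of a rank $k$ graph fixing $s$ leaves, and the \emph{assembly maps} on homology obtained by gluing leaves in pairs. They conjectured that classes assembled from pairs of elliptic cusp forms span a subspace of $H_{2n-4}(\Out(F_n))$, for odd $n$, whose dimension is quadratic in $n$. Assembled classes are easy to write down, but it is hard to decide whether they are zero. Indeed, two that were long believed to be nonzero have just been shown to vanish \cite{GVW}.

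We show that assembly does produce growth in codimension one, and at a faster rate than was predicted. Pairing off all but one of the leaves of a rank $4$ graph with $2n-7$ leaves gives a homomorphism $\Gamma_{4,2n-7}\to\Aut(F_n)$.

\begin{theoremA}
As $n\to\infty$ through even integers, the composition
$$
H_{2n-4}(\Gamma_{4,2n-7})\longrightarrow H_{2n-4}\big(\Aut(F_n)\big)\longrightarrow H_{2n-4}\big(\Out(F_n)\big)\longrightarrow H_{2n-4}\big(\GL_n(\Z)\big)
$$
has rank at least $n^3/17280-O(n^2)$.
\end{theoremA}

In particular the even-dimensional Betti numbers of $\Out(F_n)$ are unbounded, and the Church--Farb--Putman conjecture for $\Out(F_n)$ fails in codimension one.

The classes come from cuspidal automorphic representations of $\GL_4$ of level one. The self-dual ones among these correspond to Siegel cusp forms of genus two and weight $\Sym^{n-4}\otimes\det^3$, and the proof gives a linear map
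$$
S_{n-4,3}\big(\SP_4(\Z)\big)\longrightarrow H^{2n-4}\big(\Out(F_n);\C\big)
$$
whose kernel has dimension $O(n^2)$, while its source has dimension asymptotic to $n^3/17280$. This interpretation is explained in Remark~\ref{rem:siegel}. The proof of Theorem A does not depend on it.

Elliptic modular forms enter \cite{CHKV} through the isomorphism $\Out(F_2)\cong\GL_2(\Z)$. Our main task is to find a substitute for this isomorphism in rank four, where the kernel of $\Out(F_4)\to\GL_4(\Z)$ is large and no explicit cycles for the cuspidal classes are available. Let $V_m$ be the irreducible representation of $\GL_4$ with highest weight $(m,m,0,0)$. Its dimension grows like $m^4$, and for even $m$ the dimension of $H_4(\GL_4(\Z);V_m)$ grows at least like $m^3$.

\begin{theoremB}
For even $m$, the cokernel of $H_4(\Out(F_4);V_m)\to H_4(\GL_4(\Z);V_m)$ has dimension $O(m^2)$.
\end{theoremB}

Section~\ref{sec:rep} collects some facts about $V_m$. In Section~\ref{sec:torelli} we study the tropical Torelli map, which sends a graph to a cell of Voronoi's decomposition of the space of quadratic forms. We show that in rank four every obstruction to lifting a $4$-cycle comes from graphs having a loop. Section~\ref{sec:lift} bounds these obstructions and proves Theorem B. In Section~\ref{sec:cusp} we count cusp forms and use Eisenstein series to carry their classes to $\GL_n(\Z)$. Section~\ref{sec:assemble} proves Theorem A, and Section~\ref{sec:open} lists some questions. Our method says nothing about odd $n$, so it leaves open the specific conjecture of \cite{CHKV} on pairs of elliptic cusp forms.

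Several of the tools are borrowed. Testing classes of $\Out(F_n)$ in $\GL_n(\Z)$ was suggested by Bridson and Vogtmann \cite{BrV}. The fibers of the tropical Torelli map were described by Caporaso and Viviani \cite{CaV}, and Baker \cite{Bak} used the map to study the kernel of $\Out(F_3)\to\GL_3(\Z)$. We count cusp forms by the Lefschetz number method of Rohlfs and Speh \cite{RS}, and we construct Eisenstein classes by the method of Harder and Schwermer \cite{Sch}.

\section{The representations $V_m$}\label{sec:rep}

Let $L=\Z^4$ and $H=L\otimes\Q=H_1(F_4)$. Throughout, $m$ is a positive even integer and $V=V_m=\SF{(m,m)}H$, where $\SF{\lambda}$ denotes a Schur functor. Concretely, $V_m$ is the degree $m$ part of the quotient of $\Sym(\ext^2H)$ by the Pl\"ucker quadric. As a $\GL_4(\Z)$-module it is self-dual, and $-1$ acts trivially on it. All implied constants below are independent of $m$.

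\begin{lemma}\label{lem:rep}\
\begin{enumerate}
\item The restriction of $V_m$ to $\GL_3$ has $m+1$ irreducible summands. The restriction to $\GL_2$ has $O(m)$ irreducible summands of dimension at most $3$.
\item If $U$ is the group of integer points of the unipotent radical of a proper rational parabolic subgroup of $\GL_4$, then $\dim H_*(U;V_m)=O(m^2)$.
\item Let $\fn=\Hom(\Q^m,H)$. Then $\ext^q\fn$ has no nonzero $\SL_m$-invariants unless $m$ divides $q$. The invariants in $\ext^{2m}\fn$ form a copy of $V_m$, on which $\GL_m$ acts by $\det^{-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the branching rule, the summands for $\GL_3$ have highest weights $(m,a,0)$ with $0\le a\le m$. Each of these restricts to the sum of the representations of $\GL_2$ with highest weights $(b,c)$, where $m\ge b\ge a\ge c\ge0$. There are $O(m)$ such triples $(a,b,c)$ with $b-c\le2$, which gives (1).

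In (2) we may replace $U$ by its Lie algebra. By Kostant's theorem \cite{Kos}, the homology has one irreducible summand for each way of distributing the numbers $m+3,m+2,1,0$ among the blocks of the Levi subgroup. By Weyl's formula the dimension of a summand is at most the product of the differences between numbers in the same block. For a proper parabolic at most two of these differences exceed $1$.

Part (3) follows from Cauchy's formula $\ext^q(H\otimes W)=\bigoplus_{|\lambda|=q}\SF{\lambda}H\otimes\SF{\lambda'}W$ with $W=(\Q^m)^*$, since $\SF{\lambda'}W$ has $\SL_m$-invariants only when $\lambda'$ is a rectangle with $m$ rows.
\end{proof}

We will often use the following consequence of having a resolution by finitely generated free modules. If $\Gamma$ is a fixed group of type $FP_\infty$, such as $\GL_k(\Z)$ or $\Out(F_k)$, then for fixed $p$ and all finite-dimensional modules $W$,
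\begin{equation}\label{eq:crude}
\dim H_p(\Gamma;W)=O(\dim W).
\end{equation}
Given a homomorphism $\Gamma\to\Gamma'$ and a $\Gamma'$-module $W$, we write $H_*(\Gamma',\Gamma;W)$ for the homology of the mapping cone. Thus there is an exact sequence
$$
H_q(\Gamma;W)\longrightarrow H_q(\Gamma';W)\longrightarrow H_q(\Gamma',\Gamma;W)\longrightarrow H_{q-1}(\Gamma;W).
$$

\section{Graphs and Voronoi cells in rank four}\label{sec:torelli}

\subsection{Definitions}

A \emph{Voronoi cell} is the set $\sigma$ of shortest nonzero vectors, taken up to sign, of a positive definite form on the dual lattice $L^*$. The squares of these vectors span a cone of quadratic forms on $L\otimes\R$. We identify $\sigma$ with the polytope obtained by projectivizing this cone, so the faces of $\sigma$ are the cells contained in it. A cell is \emph{spanning} if its vectors span $L^*\otimes\Q$.

Let $\Vor$ be the poset of spanning cells. The interiors of these cells partition the $9$-dimensional space of positive definite forms up to scaling, and the order complex of $\Vor$ is a deformation retract of that space \cite{Ash}. Hence $\Vor$ is contractible. The same holds in every rank.

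Graphs will be finite and connected, with all vertices of valence at least three. A \emph{loop} is an edge whose endpoints coincide. By the contractibility of the spine of Outer space \cite{CV}, the category of rank $4$ graphs and forest collapses, with isomorphisms included, is a classifying space for $\Out(F_4)$. Let $\T$ be the covering category whose objects are graphs $G$ together with a \emph{marking}, by which we mean an isomorphism $H_1(G;\Z)\cong L$ taken up to sign. The group $\Delta=\PGL_4(\Z)$ acts on $\T$ and on $\Vor$. Since $-1$ acts trivially on $V$, the equivariant homology groups of $\T$ and $\Vor$ with coefficients in $V$ are $H_*(\Out(F_4);V)$ and $H_*(\GL_4(\Z);V)$.

An edge of a marked graph $G$ defines a class in $H^1(G;\Z)=L^*$ up to sign, which we call its \emph{label}. The label is zero exactly when the edge is a bridge. Two edges that are not bridges have the same label exactly when together they disconnect $G$. Let $f(G)$ be the set of nonzero labels. We use the following consequence of the classification of Voronoi cells in rank four; see \cite{LS,MV}.

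\begin{quote}
\emph{Each $f(G)$ is a spanning Voronoi cell and is a simplex. The cells obtained in this way are exactly the spanning cells of dimension at most $8$.}
\end{quote}

The cells of dimension $8$ come from $K_{3,3}$ and the triangular prism, and those of dimension $9$ are the root systems $A_4$ and $D_4$. A forest collapse $G\to G'$ gives $f(G')\subseteq f(G)$. So $f\colon\T\to\Vor$ is a $\Delta$-equivariant functor, if arrows in $\Vor$ go from a cell to its faces. It is the combinatorial form of the tropical Torelli map.

\begin{lemma}\label{lem:link}
Let $\sigma\in\Vor$ have dimension $d$, and let $\Vor_{<\sigma}$ be the poset of its proper spanning faces. Then $\widetilde H_i(\Vor_{<\sigma})=0$ for $i<d-4$.
\end{lemma}

\begin{proof}
Let $B$ be the subcomplex of $\partial\sigma\cong S^{d-1}$ formed by the faces that do not span. Then $\Vor_{<\sigma}$ is homotopy equivalent to $\partial\sigma\setminus B$. For a subspace $W$ of $L^*\otimes\Q$ the set $\sigma\cap W$ is a face of $\sigma$, since the semidefinite forms vanishing on $W^\perp$ are a face of the cone of all semidefinite forms. The closure operator $\tau\mapsto\sigma\cap\mathrm{span}(\tau)$ therefore retracts the face poset of $B$ onto a poset of proper nonzero subspaces, which has dimension at most $2$. Alexander duality gives $\widetilde H_i(\partial\sigma\setminus B)\cong\widetilde H^{d-2-i}(B)=0$ for $i<d-4$.
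\end{proof}

\subsection{The fibers}

For $\sigma\in\Vor$ let $\T_\sigma\subseteq\T_{\ge\sigma}$ be the full subcategories of $\T$ defined by $f(G)=\sigma$ and $f(G)\supseteq\sigma$. If $G$ lies in $\T_{\ge\sigma}$, the edges whose labels are not in $\sigma$ form a forest, because $\sigma$ spans. Collapsing this forest is functorial and gives a deformation retraction of $\T_{\ge\sigma}$ onto $\T_\sigma$.

Call $\sigma$ \emph{connected} if it cannot be divided into two nonempty subsets with independent spans. In general $\sigma$ splits uniquely into connected components. The components of $f(G)$ correspond to the blocks of $G$ other than bridges, and corresponding components and blocks have the same rank.

\begin{proposition}\label{prop:connected}
If $\sigma\in\Vor$ is connected and has dimension at most $8$, then $\widetilde H_*(\T_\sigma)=0$.
\end{proposition}

\begin{proof}
The category $\T_\sigma$ is nonempty, and a graph in it consists of a single block, so it has no cut points.

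We first show that $H_i(\T_\sigma)=0$ for $i>0$. A vertex $v$ of $G\in\T_\sigma$ can be blown up to an edge along any partition of its half-edges into two sets of size at least two. Call the partition \emph{admissible} if the new edge has the same label as some old edge $e$. In that case, if $p$ is the midpoint of $e$, no component of $G\setminus\{v,p\}$ contains half-edges from both sets.

Two admissible partitions at $v$ cannot cross. If they did, the four intersections of their parts would be nonempty and would give at least four components of $G\setminus\{v,p,p'\}$. But $G\setminus\{v\}$ is connected, so there are at most three components.

We can therefore blow up all admissible partitions at once, obtaining a morphism $\widehat G\to G$ in $\T_\sigma$. Any morphism $G'\to G$ in $\T_\sigma$ is the blow-up of some set of admissible partitions, since each collapsed edge has the same label as an edge that survives. Thus $\widehat G\to G$ factors uniquely through $G'$, and $\widehat G$ is also the maximal blow-up of $G'$. It follows that $G\mapsto\widehat G$ is a functor with a natural transformation to the identity. It retracts $\T_\sigma$ onto the full subcategory of graphs with no admissible partitions. This subcategory is a groupoid with finite automorphism groups, so it has no rational homology in positive degrees.

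It remains to show that $\T_\sigma$ is connected. An automorphism of $L^*$ fixing every vector of $\sigma$ up to sign is $\pm1$, because $\sigma$ is connected. So an object of $\T_\sigma$ is determined by its underlying labeled graph. Each object collapses to one with exactly one edge of each label, and any two such graphs have the same matroid. By Whitney's theorem \cite{Whi} they are related by a sequence of twists. In a twist, the graph is a union of connected subgraphs $A$ and $B$ meeting in two vertices $u$ and $v$, and one of the subgraphs is reattached with $u$ and $v$ interchanged.

The ranks of $A$ and $B$ add up to $3$, so we may assume $A$ has rank at most $1$. Now $A$ is a chain of blocks from $u$ to $v$, its other vertices have valence at least three, and its edges have distinct labels. Hence $A$ is a single edge, a bigon, or an edge $e$ followed by a bigon. In the first two cases the twist does not change the labeled graph. In the third, say the bigon contains $v$. Then $B$ has at least two half-edges at $v$, since a single one would have the same label as $e$. Blow up $v$ so as to separate the bigon from $B$. The bigon now has an edge at each end, both with the label of $e$. Collapsing one gives the original graph, and collapsing the other gives its twist.
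\end{proof}

\begin{lemma}\label{lem:twotwo}
If $\sigma\in\Vor$ has two components, both of rank two, then $\sigma$ has dimension $5$ and $\widetilde H_i(\T_\sigma)=0$ for $i\le1$.
\end{lemma}

\begin{proof}
A graph in $\T_\sigma$ consists of two copies of the theta graph $\Theta$, joined at a point or by a bridge. So $\sigma$ has six elements. Collapsing the bridge is a deformation retraction, after which a graph is specified by a cell of $\Theta\times\Theta$ recording the point of contact. Let $\iota$ be the involution of $\Theta$ reversing all three edges. The only nontrivial symmetry of the pair of theta graphs that preserves the marking is $\iota\times\iota$. Hence $H_*(\T_\sigma)$ is the $(\iota\times\iota)$-invariant part of $H_*(\Theta\times\Theta)$. The lemma follows since $\iota$ acts by $-1$ on $H_1(\Theta)$.
\end{proof}

\subsection{Reduction to graphs with a loop}

A \emph{coloop} of $\sigma\in\Vor$ is an element whose removal leaves a set that does not span, that is, a component of rank one. Let $\Vor^\ell\subset\Vor$ consist of the cells that have a coloop. A coloop of $\sigma$ is a coloop of every spanning face of $\sigma$, so $\Vor^\ell$ is closed under passing to spanning faces.

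The category $\T^\ell=f^{-1}(\Vor^\ell)$ consists exactly of the graphs that have a loop. Indeed, the label of a loop is a coloop. Conversely, suppose $G$ has a block of rank one. The tree of blocks of $G$ has at least two extremal blocks, and these have positive rank. Since $2+2+1>4$, one of them has rank one. An extremal block of rank one is a loop, as there are no vertices of valence two.

For $\W=\Vor$ or $\Vor^\ell$, let $D(\W)$ be the mapping cone of $f_*\colon C_*(f^{-1}\W)\to C_*(\W)$. This is a complex of $\Q[\Delta]$-modules, and we denote the hyperhomology of $\Delta$ with coefficients in $D(\W)\otimes V$ by $R_*(\W)$. Thus
$$
R_*(\Vor)=H_*\big(\GL_4(\Z),\Out(F_4);V\big).
$$

\begin{proposition}\label{prop:loops}
The map $R_4(\Vor^\ell)\to R_4(\Vor)$ is surjective.
\end{proposition}

\begin{proof}
It suffices to show that $D(\Vor)/D(\Vor^\ell)$ has no homology in degrees at most $4$.

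As in the proof of Quillen's Theorem A, the category $f^{-1}\W$ is the homotopy colimit over $\sigma\in\W$ of the categories $\T_{\ge\sigma}\cap f^{-1}\W$, and $f$ corresponds to the projection to $\W$. We may replace each of these categories by $\T_{\ge\sigma}$, since both retract onto $\T_\sigma$. So $D(\W)$ is quasi-isomorphic, naturally in $\W$, to the total complex which has
$$
\bigoplus_{\sigma_0\supsetneq\cdots\supsetneq\sigma_p\ \text{in }\W}\widetilde C_q(\T_{\ge\sigma_0})
$$
in degree $p+q+1$. Here $\widetilde C_*$ denotes augmented chains, beginning in degree $-1$.

Filter by the dimension of $\sigma_0$. The homology of the associated graded complex of $D(\Vor)/D(\Vor^\ell)$ is then the sum over $\sigma\notin\Vor^\ell$ of the groups
$$
\widetilde H_i(\Vor_{<\sigma})\otimes\widetilde H_q(\T_\sigma),\qquad\text{placed in degree } i+q+2.
$$
There are three kinds of cells without a coloop. If $\sigma$ has dimension $9$, then $\T_\sigma$ is empty, so $q=-1$, and $i\ge5$ by Lemma~\ref{lem:link}. If $\sigma$ is connected and of smaller dimension, it contributes nothing by Proposition~\ref{prop:connected}. Otherwise $\sigma$ has two components of rank two, and Lemmas~\ref{lem:link} and~\ref{lem:twotwo} give $i\ge1$ and $q\ge2$. So every nonzero group lies in degree at least $5$.
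\end{proof}

\section{Lifting classes from $\GL_4(\Z)$ to $\Out(F_4)$}\label{sec:lift}

We recall from \cite{CHKV} that $\Gamma_{0,s}$ is trivial and that $\Gamma_{1,s}=\Z^{s-1}\rtimes\{\pm1\}$. For $k\ge2$ the group $\Gamma_{k,s}$ is an extension of $\Out(F_k)$ by $F_k^{\,s}$, and it is isomorphic to $F_k^{\,s-1}\rtimes\Aut(F_k)$ when $s\ge1$.

\subsection{A rank three graph with a handle}

Gluing together the two leaves of a rank three graph gives a homomorphism $\Gamma_{3,2}\to\Out(F_4)$. Its image in $\GL_4(\Z)$ is the affine group $P=U\rtimes\GL_3(\Z)$, where $U=\Z^3$. The subgroup $F_3^{\,2}$ maps onto $U$ by $(u,v)\mapsto[u]-[v]$.

\begin{lemma}\label{lem:handle}
$\dim H_4(P,\Gamma_{3,2};V)=O(m^2)$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem:rep}(2) and \eqref{eq:crude} give $\dim H_4(P;V)=O(m^2)$. So it suffices to bound $H_3(\Gamma_{3,2};V)$. We do this by bounding the three groups $H_{3-q}\big(\Out(F_3);H_q(F_3^{\,2};V)\big)$, for $q=0,1,2$.

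For $q=0$ the coefficient module is $H_0(U;V)$, and again Lemma~\ref{lem:rep}(2) and \eqref{eq:crude} apply.

For $q=1$, let $N\cong[F_3,F_3]\rtimes F_3$ be the kernel of $F_3^{\,2}\to U$. It acts trivially on $V$. As a $U$-module, $H_1(N)$ is an extension of the trivial module $\Q^3$ by the trivial module $\ext^2\Q^3$. Hence
$$
\dim H_1(F_3^{\,2};V)\le\dim H_1(U;V)+6\dim H_0(U;V)=O(m^2),
$$
and we conclude by \eqref{eq:crude}.

For $q=2$ the coefficient module is large, but it has few composition factors. Filter $V$ by $P$-submodules so that $U$ acts trivially on the successive quotients. This shows that the composition factors of the $\Out(F_3)$-module $H_2(F_3^{\,2};V)$ are among those of the $\GL_3(\Z)$-module $\Q^3\otimes\Q^3\otimes V$, counted with multiplicity. By Lemma~\ref{lem:rep}(1) and Zariski density there are at most $9(m+1)$ of these, and each is an irreducible algebraic representation $S$ of $\GL_3$.

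Let $I$ be the kernel of $\Out(F_3)\to\GL_3(\Z)$, which is finitely generated \cite{Mag}. We have $H_1(\GL_3(\Z);S)=0$ by \cite[\S16]{BMS}, so by Schur's lemma
$$
\dim H_1\big(\Out(F_3);S\big)\le\dim H_0\big(\GL_3(\Z);H_1(I)\otimes S\big)\le\dim H_1(I).
$$
The group with $q=2$ therefore has dimension $O(m)$.
\end{proof}

\subsection{Proof of Theorem B}

The cokernel in the theorem embeds in $R_4(\Vor)$. By Proposition~\ref{prop:loops} it is enough to show that the image of $R_4(\Vor^\ell)$ in $R_4(\Vor)$ has dimension $O(m^2)$.

For a nonempty finite set $S$, the chain complex $\cdots\to\ext^2\Q[S]\to\Q[S]$ of the simplex on $S$ is a resolution of $\Q$. Apply this to the set of loops of a graph in $\T^\ell$, and to the set of coloops of a cell in $\Vor^\ell$. Both sets are functorial, and $f$ sends distinct loops to distinct coloops. We obtain a spectral sequence converging to $R_*(\Vor^\ell)$. Its term $E^1_{j-1,q}$, for $1\le j\le4$, is the alternating part of the $q$th relative equivariant homology of the functor
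$$
\{\text{graphs with $j$ distinct ordered loops}\}\longrightarrow\{\text{cells with $j$ distinct ordered coloops}\}.
$$

We identify the two sides. Deleting the chosen loops leaves a graph of rank $4-j$ with $j$ marked points. The category of these is a classifying space for $\Gamma_{4-j,j}$ \cite{Hat,BF}, and reversing the loops contributes a factor $\{\pm1\}^j$. On the other side, $j$ coloops $v_1,\dots,v_j$ of a cell determine a splitting $L^*=W\oplus\Z v_1\oplus\cdots\oplus\Z v_j$, where $W$ is generated by the remaining vectors. These vectors form an arbitrary spanning cell of $W$, so the cells giving a fixed splitting form a contractible poset. The group $\GL_4(\Z)$ acts transitively on splittings, with stabilizer $\GL_{4-j}(\Z)\times\{\pm1\}^j$.

Let $V^{(j)}\subseteq V$ be the subspace fixed by $\{\pm1\}^j$. We conclude that $E^1_{j-1,q}$ is a direct summand of
$$
H_q\big(\GL_{4-j}(\Z),\Gamma_{4-j,j};V^{(j)}\big).
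$$
Note that $-1\in\GL_{4-j}(\Z)$ acts trivially on $V^{(j)}$. In total degree $4$ we have $q=5-j$, and we take the four values of $j$ in turn.

For $j=4$ both groups are trivial, so the term is zero.

For $j=3$ the term embeds in $H_1(\Gamma_{1,3};V^{(3)})$. This is zero because $-1$ acts on $H_1(\Z^2)\otimes V^{(3)}$ by negation.

For $j=2$ the term embeds in $H_2(\Gamma_{2,2};V^{(2)})$, since $\GL_2(\Z)$ is virtually free. In the spectral sequence of $F_2^{\,2}\to\Gamma_{2,2}\to\GL_2(\Z)$, the row with coefficients $H_1(F_2^{\,2})\otimes V^{(2)}$ vanishes, again because $-1$ acts by negation. This leaves $H_0\big(\GL_2(\Z);\Q^2\otimes\Q^2\otimes V^{(2)}\big)$. Only summands of $V^{(2)}$ of dimension $1$ or $3$ contribute to this group, and each contributes at most one dimension. So its dimension is $O(m)$ by Lemma~\ref{lem:rep}(1).

For $j=1$ we only need the image of the term in $R_4(\Vor)$. The edge homomorphism is induced by attaching a loop at the marked point. The corresponding map $\Gamma_{3,1}\to\Out(F_4)$ factors through $\Gamma_{3,2}$, since we can first double the marked point and then join the two copies by an edge. So the edge homomorphism factors as
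$$
H_4\big(\GL_3(\Z),\Gamma_{3,1};V^{(1)}\big)\longrightarrow H_4(P,\Gamma_{3,2};V)\longrightarrow R_4(\Vor),
$$
and it has rank $O(m^2)$ by Lemma~\ref{lem:handle}. Adding the four bounds proves the theorem. \qed

\section{Cusp forms and Eisenstein series}\label{sec:cusp}

\subsection{Counting cusp forms}

Let $\Pi_m$ be the set of cuspidal automorphic representations $\pi$ of $\PGL_4(\A)$ that are unramified at every finite prime and have the same infinitesimal character as $V_m$. We use three standard facts.
\begin{enumerate}
\item[(a)] For $\pi\in\Pi_m$ the group $H^i(\fsl_4,\OO(4);\pi_\infty\otimes V^*)$ has dimension one for $i=4,5$ and is zero otherwise \cite[Lemme 3.14]{Clo}. Each $\pi$ occurs in the space of cusp forms with multiplicity one.
\item[(b)] The direct sum of these groups over $\Pi_m$ injects into $H^i(\GL_4(\Z);V^*\otimes\C)$ \cite{Bor}.
\item[(c)] A class that vanishes on the Borel--Serre boundary comes from the discrete spectrum \cite{BG}. A discrete representation of $\GL_4$ that is not cuspidal is either a character or the Speh representation attached to a cuspidal representation of $\GL_2$ \cite{MW1}.
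\end{enumerate}

\begin{proposition}\label{prop:count}
$|\Pi_m|\ge m^3/17280-O(m^2)$.
\end{proposition}

\begin{proof}
The cohomology of the Borel--Serre boundary is built from the cohomology of the finitely many standard proper parabolic subgroups. By Lemma~\ref{lem:rep}(2) and \eqref{eq:crude} it has dimension $O(m^2)$. Characters do not contribute in (c), since $m>0$. A Speh representation could only come from a classical cusp form of level one and odd weight $m+3$, and there are none. Therefore
\begin{equation}\label{eq:upper}
\dim H^*\big(\GL_4(\Z);V\big)\le2|\Pi_m|+O(m^2).
\end{equation}

We bound the left side from below by a Lefschetz number. Embed $\Delta=\PGL_4(\Z)$ in $\GL(\ext^2H)/\{\pm1\}$ and adjoin the Hodge star $*$. Conjugation by $*$ acts on $\Delta$ as inverse transpose, so we obtain an arithmetic group $\widetilde\Delta$ containing $\Delta$ with index two. It preserves the Pl\"ucker quadric up to sign, and so it acts on $V_m$, as $m$ is even. Brown's formula \cite{Bro} states that for a finite-dimensional $\Q[\widetilde\Delta]$-module $W$,
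$$
\sum_i(-1)^i\dim H^i(\widetilde\Delta;W)=\sum_{[g]}\chi\big(Z(g)\big)\tr(g\mid W).
$$
The sum runs over the finitely many conjugacy classes of elements of finite order, $Z(g)$ is the centralizer in $\widetilde\Delta$, and $\chi$ is the rational Euler characteristic. Apply this to $V$ and to its twist by the nontrivial character of $\widetilde\Delta/\Delta$, and subtract. The cohomology groups of these two modules add up to $H^*(\Delta;V)$, so
\begin{equation}\label{eq:lefschetz}
\dim H^*\big(\GL_4(\Z);V\big)\ge2\,\Big|\sum_{[g]\not\subset\Delta}\chi\big(Z(g)\big)\tr(g\mid V_m)\Big|.
\end{equation}

Represent $g\notin\Delta$ by a matrix on $\ext^2H$, and suppose it multiplies the quadric by $\epsilon=\pm1$. Then $\tr(g\mid V_m)$ is the coefficient of $t^m$ in
$$
(1-\epsilon t^2)/\det(1-tg).
$$
The six eigenvalues of $g$ are roots of unity, and they are permuted by $\lambda\mapsto\bar\lambda$ and by $\lambda\mapsto\epsilon/\lambda$. If one of them has multiplicity at least four, it must be $\pm1$ and we must have $\epsilon=1$, so the numerator cancels one factor. Hence all poles have order at most three, and the trace is $O(m^2)$, unless $\pm g$ is a reflection. For a reflection the series is $(1-t)^{-4}$ and the trace is $\binom{m+3}{3}$.

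Write $g=\ext^2\gamma\circ*$ with $\gamma\in\GL_4(\Z)$. It acts on $\PGL_4$ by $x\mapsto\gamma\,{}^tx^{-1}\gamma^{-1}$, so it is an involution exactly when $\gamma$ is symmetric or antisymmetric. The fixed subgroup has dimension $6$ in the first case and $10$ in the second. Thus $\pm g$ is a reflection exactly when $\gamma$ is antisymmetric. All unimodular alternating forms on $\Z^4$ are equivalent, so these elements form a single conjugacy class. The centralizer of such an element contains $\SP_4(\Z)/\{\pm1\}$ with index four. Since $\chi(\SP_4(\Z))=\zeta(-1)\zeta(-3)=-1/1440$ \cite{Har}, we get $\chi(Z(g))=-1/2880$.

The right side of \eqref{eq:lefschetz} is therefore $m^3/8640+O(m^2)$. Comparing with \eqref{eq:upper} finishes the proof.
\end{proof}

\subsection{From $\GL_4(\Z)$ to $\GL_n(\Z)$}

Let $n=m+4$, and consider the group of block upper triangular matrices
$$
Q=\Hom(\Z^m,L)\rtimes\GL_4(\Z)\subset\GL_n(\Z).
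$$
Multiplication by $2$ on $\Hom(\Z^m,L)$ defines an endomorphism of $Q$, which acts by $2^q$ on the $q$th row of the Leray--Serre spectral sequence. So the spectral sequence degenerates, and the eigenspaces give a canonical decomposition
\begin{equation}\label{eq:Q}
H_i(Q)=\bigoplus_{p+q=i}H_p\big(\GL_4(\Z);\ext^q\fn\big).
\end{equation}
The summand $V\subset\ext^{2m}\fn$ of Lemma~\ref{lem:rep}(3) now gives a map
$$
\kappa\colon H_4\big(\GL_4(\Z);V\big)\longrightarrow H_{2m+4}(Q)\longrightarrow H_{2n-4}\big(\GL_n(\Z)\big).
$$

\begin{proposition}\label{prop:eisenstein}
For $m\ge4$ the map $\kappa$ has rank at least $|\Pi_m|$.
\end{proposition}

\begin{proof}
Let $\pi\in\Pi_m$, and let $\omega$ be a cocycle generating $H^4(\fsl_4,\OO(4);\pi_\infty\otimes V^*)$. By (b) it suffices to show that the class of $\omega$ in $H^4(\GL_4(\Z);V^*\otimes\C)$ lies in the image of the dual map $\kappa^*$.

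Let $MN$ be the standard parabolic subgroup of $\GL_n$ with $M=\GL_4\times\GL_m$, and let $\delta$ be its modulus character. The corresponding subalgebra of $\fsl_n(\R)$ is
$$
\mathfrak p=\fsl_4\oplus\fsl_m\oplus\mathfrak a\oplus\fn_\R,
$$
where $\mathfrak a$ is one-dimensional. Let $J$ be the representation of $\GL_n(\R)$ unitarily induced from $\pi_\infty\boxtimes1$. Evaluation at the identity gives an isomorphism of complexes \cite[Chapter III]{BW}
$$
C^*\big(\fsl_n,\OO(n);J\big)\cong C^*\big(\mathfrak p,\OO(4)\times\OO(m);\pi_\infty\otimes\delta^{1/2}\big).
$$
Using the inclusion $V^*\subset\ext^{2m}\fn^*$, regard $\omega$ as a cochain of degree $2m+4$ on the right. It is a cocycle for the following three reasons. The algebra $\fn$ is abelian and acts trivially on the coefficients. Both $\fsl_m$ and $\OO(m)$ act trivially on $V^*$. Finally, $\mathfrak a$ acts on $V^*$ by $\delta^{-1/2}$, because $2m$ is half the dimension of $\fn$.

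The representation $\pi\boxtimes1$ lies in the discrete spectrum of $M$. Tensoring with the spherical vectors at the finite primes, we view each $\OO(n)$-finite vector $\varphi\in J$ as a function on $M(\Q)N(\A)\backslash\GL_n(\A)$, and we form its Eisenstein series $E(\varphi,s)$. Eisenstein series induced from the discrete spectrum are holomorphic on the unitary axis \cite{Lan,MW2}. Hence $\varphi\mapsto E(\varphi,0)$ is an $(\fsl_n,\OO(n))$-homomorphism from $J$ to the automorphic forms for $\GL_n(\Z)$. It carries our cocycle to a closed $\GL_n(\Z)$-invariant form $\Omega$ of degree $2n-4$ on the symmetric space.

To compute $\kappa^*[\Omega]$, restrict $\Omega$ to the orbit of the base point under $N(\R)\rtimes\SL_4(\R)$. This orbit is contractible and $Q$ acts properly on it. Averaging over the torus $N(\Z)\backslash N(\R)$ does not change the cohomology class, and the decomposition of the averaged form by bidegree is dual to \eqref{eq:Q}. So $\kappa^*[\Omega]$ is represented by the $V^*$-component of the averaged form in bidegree $(4,2m)$. Its coefficients are the constant terms along $N$ of the series $E(\varphi,0)$, restricted to matrices in $\GL_4(\R)$ of determinant $\pm1$.

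For $\mathrm{Re}(s)$ large, the constant term of $E(\varphi,s)$ is a sum over the five double cosets of $MN$ in $\GL_n$; see \cite[II.1.7]{MW2} for this calculation. The cosets are indexed by the number $k\in\{0,\dots,4\}$ of coordinates exchanged between the two blocks. The term $k=0$ restricts to $\varphi$. The terms with $k=1,2,3$ involve a constant term of $\pi$ along a proper parabolic subgroup, so they vanish. For $k=4$ the factor $\GL_4$ is conjugated into $\GL_m$, where the inducing representation is a character. That term is therefore constant on matrices of determinant $\pm1$ in $\GL_4(\R)$.

By analytic continuation, the restricted constant term at $s=0$ is also the sum of $\varphi$ and a constant function. It follows that $\kappa^*[\Omega]$ is represented by $\omega+\omega'$, where $\omega'$ is a cocycle in $C^4(\fsl_4,\OO(4);V^*)$. This complex is acyclic, since $V^*$ is a nontrivial irreducible finite-dimensional representation. Thus $\kappa^*[\Omega]=[\omega]$.
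\end{proof}

\section{Assembling the classes}\label{sec:assemble}

\begin{proof}[Proof of Theorem A]
Let $n=m+4$ with $m>4$ even, and write $F_n=F_4*\langle y_1,\dots,y_m\rangle$. The gluing homomorphism
$$
\Gamma_{4,2m+1}=F_4^{\,2m}\rtimes\Aut(F_4)\longrightarrow\Aut(F_n)
$$
is the standard inclusion on $\Aut(F_4)$. It sends $(u_1,v_1,\dots,u_m,v_m)$ to the automorphism that fixes $F_4$ and takes $y_i$ to $u_i^{-1}y_iv_i$. Its image in $\GL_n(\Z)$ lies in $Q$, so we have a map of extensions
$$
\begin{array}{ccccc}
F_4^{\,2m}&\longrightarrow&\Gamma_{4,2m+1}&\longrightarrow&\Aut(F_4)\\
\downarrow&&\downarrow&&\downarrow\\
\Hom(\Z^m,L)&\longrightarrow&Q&\longrightarrow&\GL_4(\Z).
\end{array}
$$

The spectral sequence of the top row degenerates at $E^2$. Indeed, there is an $\Aut(F_4)$-equivariant quasi-isomorphism from the bar complex of $F_4$ to the complex with $\Q$ in degree $0$, $H$ in degree $1$ and zero differential. Taking tensor powers gives the same statement for $F_4^{\,2m}$. In particular, every element of
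$$
E^2_{4,2m}=H_4\big(\Aut(F_4);H^{\otimes2m}\big)
$$
is the leading term of a class in $H_{2m+4}(\Gamma_{4,2m+1})$ of filtration at most $4$.

On the homology of the kernels in degree $2m$, the map $H^{\otimes2m}\to\ext^{2m}\fn$ is
$$
a_1\otimes b_1\otimes\cdots\otimes a_m\otimes b_m\longmapsto\pm\bigwedge_{i=1}^m(a_i\otimes y_i^*)\wedge(b_i\otimes y_i^*).
$$
Its image is the whole weight space on which the diagonal torus of $\GL_m$ acts by $\det^{-2}$. By Lemma~\ref{lem:rep}(3) this weight space contains $V$. Composing with the projection onto the $\SL_m$-invariants thus gives a surjection $H^{\otimes2m}\to V$ of representations of $\GL_4$, and this surjection splits. Now consider
$$
\rho\colon H_4\big(\Aut(F_4);H^{\otimes2m}\big)\longrightarrow H_4\big(\Aut(F_4);V\big)\longrightarrow H_4\big(\Out(F_4);V\big)\longrightarrow H_4\big(\GL_4(\Z);V\big).
$$
We have just seen that the first arrow is surjective. The second is surjective by Kawazumi's splitting theorem \cite{Kaw}. (One can also use the chain-level splitting of \cite{CHKV}, which places the basepoint at each vertex $v$ with weight $|v|-2$ and works with coefficients in any $\Q[\Out(F_4)]$-module.) By Theorem B, the image of $\rho$ therefore has codimension $O(m^2)$.

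Let $z\in H_{2m+4}(\Gamma_{4,2m+1})$ have filtration at most $4$ and leading term $x\in E^2_{4,2m}$. We claim that $z$ maps to $\kappa(\rho(x))$ in $H_{2n-4}(\GL_n(\Z))$. The image of $z$ in the sum \eqref{eq:Q} has components only for $p\le4$, and the component with $p=4$ is the image of $x$. The group $\SL_m(\Z)$ normalizes $Q$ inside $\GL_n(\Z)$, so the map $H_*(Q)\to H_*(\GL_n(\Z))$ factors through the $\SL_m(\Z)$-coinvariants. For $p<4$ we have $2m<q\le2m+4<3m$, so these coinvariants vanish by Lemma~\ref{lem:rep}(3) and Zariski density. For $p=4$ they are $H_4(\GL_4(\Z);V)$, and the image of $z$ there is $\rho(x)$. This proves the claim.

The composition in Theorem A thus has rank at least that of $\kappa\circ\rho$. By Propositions~\ref{prop:eisenstein} and~\ref{prop:count}, this rank is at least
$$
|\Pi_m|-O(m^2)\ge\frac{n^3}{17280}-O(n^2).\qedhere
$$
\end{proof}

\begin{remark}\label{rem:siegel}
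In dual form, the proof assigns to each $\pi\in\Pi_{n-4}$ the pullback of $[\Omega]$ to $H^{2n-4}(\Out(F_n);\C)$, and shows that the space of linear relations among these classes has dimension $O(n^2)$.

By Arthur's classification, as made explicit in \cite[\S9.1]{CL}, the self-dual members of $\Pi_m$ correspond to a basis of Hecke eigenforms in the space $S_{m,3}(\SP_4(\Z))$ of Siegel cusp forms of weight $\Sym^m\otimes\det^3$. This gives the map described in the introduction. The dimensions of these spaces, conjectured by Ibukiyama and established in \cite{Pet}, are given by
$$
\sum_m\dim S_{m,3}\big(\SP_4(\Z)\big)\,t^m=\frac{t^{36}}{(1-t^6)(1-t^8)(1-t^{10})(1-t^{12})}.
$$
For even $m$ the coefficient is $m^3/17280+O(m^2)$, which provides an independent check on the constant in Proposition~\ref{prop:count}.
\end{remark}

\section{Open Questions}\label{sec:open}

The error term in Theorem B bounds the size of an obstruction group. We have not shown that any cuspidal class is actually obstructed.

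\begin{question}
Is the map $S_{n-4,3}(\SP_4(\Z))\to H^{2n-4}(\Out(F_n);\C)$ injective for every even $n$? The first case in which the source is nonzero is $n=40$.
\end{question}

For odd $n$ the group $H_{2n-4}(\Out(F_n))$ vanishes when $n=3,5,7$ \cite{Bar,GVW}, while the conjecture of \cite{CHKV} on pairs of cusp forms predicts at least quadratic growth.

\begin{question}
Is $\dim H_{2n-4}(\Out(F_n))$ unbounded for odd $n$?
\end{question}

Finally, the odd-dimensional homology of $\Out(F_n)$ grows superexponentially, whereas the arithmetic classes found here are only polynomial in number.

\begin{question}
Does the total even-dimensional homology of $\Out(F_n)$ grow faster than every polynomial in $n$?
\end{question}

\begin{thebibliography}{99}

\bibitem{Ash} A.~Ash, \emph{Small-dimensional classifying spaces for arithmetic subgroups of general linear groups}, Duke Math. J. 51 (1984).

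\bibitem{Bak} O.~Baker, \emph{The Jacobian map on Outer space}, Ph.D. thesis, Cornell University, 2011.

\bibitem{Bar} L.~Bartholdi, \emph{The rational homology of the outer automorphism group of $F_7$}, New York J. Math. 22 (2016).

\bibitem{BMS} H.~Bass, J.~Milnor and J.-P.~Serre, \emph{Solution of the congruence subgroup problem for $\SL_n$ $(n\ge3)$ and $\SP_{2n}$ $(n\ge2)$}, Publ. Math. IH\'ES 33 (1967).

\bibitem{BF} M.~Bestvina and M.~Feighn, \emph{The topology at infinity of $\Out(F_n)$}, Invent. Math. 140 (2000).

\bibitem{Bor} A.~Borel, \emph{Stable real cohomology of arithmetic groups II}, in Manifolds and Lie groups, Progr. Math. 14, Birkh\"auser, 1981.

\bibitem{BG} A.~Borel and H.~Garland, \emph{Laplacian and the discrete spectrum of an arithmetic group}, Amer. J. Math. 105 (1983).

\bibitem{BW} A.~Borel and N.~Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.

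\bibitem{BoV} M.~Borinsky and K.~Vogtmann, \emph{The Euler characteristic of the moduli space of graphs}, Adv. Math. 432 (2023).

\bibitem{BrV} M.~Bridson and K.~Vogtmann, \emph{Automorphism groups of free groups, surface groups and free abelian groups}, arXiv:math/0507612.

\bibitem{Bro} K.~S.~Brown, \emph{Complete Euler characteristics and fixed-point theory}, J. Pure Appl. Algebra 24 (1982).

\bibitem{CaV} L.~Caporaso and F.~Viviani, \emph{Torelli theorem for graphs and tropical curves}, Duke Math. J. 153 (2010).

\bibitem{CL} G.~Chenevier and J.~Lannes, \emph{Automorphic forms and even unimodular lattices}, Springer, 2019.

\bibitem{CFP} T.~Church, B.~Farb and A.~Putman, \emph{A stability conjecture for the unstable cohomology of $\SL_n\Z$, mapping class groups, and $\Aut(F_n)$}, arXiv:1208.3216.

\bibitem{Clo} L.~Clozel, \emph{Motifs et formes automorphes: applications du principe de fonctorialit\'e}, in Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.

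\bibitem{CHKV} J.~Conant, A.~Hatcher, M.~Kassabov and K.~Vogtmann, \emph{Assembling homology classes in automorphism groups of free groups}, Comment. Math. Helv. 91 (2016), 751--806.

\bibitem{CKV} J.~Conant, M.~Kassabov and K.~Vogtmann, \emph{Hairy graphs and the unstable homology of $\mathrm{Mod}(g,s)$, $\Out(F_n)$ and $\Aut(F_n)$}, J. Topol. 6 (2013), 119--153.

\bibitem{CV} M.~Culler and K.~Vogtmann, \emph{Moduli of graphs and automorphisms of free groups}, Invent. Math. 84 (1986).

\bibitem{Gal} S.~Galatius, \emph{Stable homology of automorphism groups of free groups}, Ann. of Math. 173 (2011).

\bibitem{GVW} M.~Grego, T.~V\'itek and T.~Willwacher, \emph{The homology of $\Out(F_8)$ and $\Aut(F_7)$}, arXiv:2609.30872.

\bibitem{Har} G.~Harder, \emph{A Gauss--Bonnet formula for discrete arithmetically defined groups}, Ann. Sci. \'Ec. Norm. Sup. 4 (1971).

\bibitem{Hat} A.~Hatcher, \emph{Homological stability for automorphism groups of free groups}, Comment. Math. Helv. 70 (1995).

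\bibitem{Kaw} N.~Kawazumi, \emph{Cohomological aspects of Magnus expansions}, arXiv:math/0505497.

\bibitem{Kos} B.~Kostant, \emph{Lie algebra cohomology and the generalized Borel--Weil theorem}, Ann. of Math. 74 (1961).

\bibitem{KMP} A.~Kupers, J.~Miller and P.~Patzt, preprint on the nonvanishing of the Morita classes, as reported in \cite{GVW}.

\bibitem{Lan} R.~P.~Langlands, \emph{On the functional equations satisfied by Eisenstein series}, Lecture Notes in Math. 544, Springer, 1976.

\bibitem{LS} R.~Lee and R.~H.~Szczarba, \emph{On the torsion in $K_4(\Z)$ and $K_5(\Z)$}, Duke Math. J. 45 (1978).

\bibitem{Mag} W.~Magnus, \emph{\"Uber $n$-dimensionale Gittertransformationen}, Acta Math. 64 (1935).

\bibitem{MV} M.~Melo and F.~Viviani, \emph{Comparing perfect and 2nd Voronoi decompositions: the matroidal locus}, Math. Ann. 354 (2012).

\bibitem{MW1} C.~M{\oe}glin and J.-L.~Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ec. Norm. Sup. 22 (1989).

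\bibitem{MW2} C.~M{\oe}glin and J.-L.~Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.

\bibitem{Mor} S.~Morita, \emph{Structure of the mapping class groups of surfaces: a survey and a prospect}, Geom. Topol. Monogr. 2 (1999).

\bibitem{Pet} D.~Petersen, \emph{Cohomology of local systems on the moduli of principally polarized abelian surfaces}, Pacific J. Math. 275 (2015).

\bibitem{RS} J.~Rohlfs and B.~Speh, \emph{Automorphic representations and Lefschetz numbers}, Ann. Sci. \'Ec. Norm. Sup. 22 (1989).

\bibitem{Sch} J.~Schwermer, \emph{Kohomologie arithmetisch definierter Gruppen und Eisensteinreihen}, Lecture Notes in Math. 988, Springer, 1983.

\bibitem{Whi} H.~Whitney, \emph{2-isomorphic graphs}, Amer. J. Math. 55 (1933).

\end{thebibliography}

\end{document}
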